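# Gaussian tails and the sharp modulus of continuity for nonlinear diffusions driven by space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Otto and Weber proved stretched exponential moments for the $C^\alpha$ norms, $\alpha<1/2$, of the stationary solution of $\partial_tu=\partial_x^2\pi(u)-u+\xi$, assuming that $\pi$ is uniformly elliptic and $\pi''$ is bounded. We prove Gaussian moments for the Lévy modulus $\sqrt{\rho\log(1/\rho)}$, with no assumption on $\pi''$. Both the modulus and the integrability are optimal. We also remove uniform ellipticity and allow multiplicative noise. In particular, solutions of the porous medium equation driven by space-time white noise are Hölder continuous.

## 1. Results

Let $\xi$ be space-time white noise on $\mathbb R^2$ with respect to a filtration $(\mathcal F_t)$ satisfying the usual conditions. Write
$$z=(t,x),\qquad \rho(z,z')=|t-t'|^{1/2}+|x-x'|,\qquad Q_r=(-r,0)\times(-r,r).$$
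Let $[u]_\alpha$ be the $\alpha$-Hölder seminorm on $\overline{Q_1}$ with respect to $\rho$.

### Previous results

Otto and Weber [1] considered the stationary solution of
$$\partial_tu=\partial_x^2\pi(u)-u+\xi,\qquad \lambda\le\pi'\le1, \tag{1}$$
where $\lambda>0$. Assuming also that $\pi''$ is bounded, they proved
$$\mathbb E\exp\big([u]_\alpha^{2\alpha_0/\alpha}/C\big)\le2\qquad(\alpha_0<\alpha<\tfrac12). \tag{2}$$
Here $\alpha_0(\lambda)$ is a De Giorgi–Nash exponent, and $C$ depends on $\lambda$, $\alpha$ and $\|\pi''\|_\infty$. They obtained Gaussian moments only for exponents up to $\alpha_0$. Their later paper [2] treats all dimensions, with the same stretched exponent and the same regularity assumption. Kunick [3] gives a first-order expansion in that setting.

For $\pi(u)=|u|^{m-1}u$ with $m>1$, Dareiotis, Gerencsér and Gess [4] constructed solutions with multiplicative space-time white noise. These lie in $L^{m+1}_tW_x^{s,m+1}$ for all $s<1/(m+1)$, which just fails to imply continuity. The results of [5, 6] concern more regular noise and Sobolev or Besov norms.

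To my knowledge, (2) has not been improved, and continuity was not known in the setting of [4].

### The uniformly elliptic equation

The stationary solution of (1) is constructed in Lemma 8.

**Theorem 1.** *Let $\pi$ be Lipschitz with $\lambda\le\pi'\le1$ a.e. The stationary solution of (1) is continuous, and the following hold with $C=C(\lambda)$.*

*(a) For all $z\ne z'$,*
$$\mathbb E\exp\frac{|u(z)-u(z')|^2}{C\rho(z,z')}\le2 .$$
*Moreover, with $\rho=\rho(z,z')$,*
$$\mathbb E\exp\Big(\frac1C\sup_{z\neq z'\in\overline{Q_1}}\frac{|u(z)-u(z')|^2}{\rho\log(e+1/\rho)}\Big)\le2 .$$
*In particular, $\mathbb E\exp\big((1-2\alpha)[u]_\alpha^2/C\big)\le2$ for every $\alpha\in(0,\frac12)$.*

*(b) The modulus and the integrability are optimal for every such $\pi$. Almost surely*
$$\frac1C\le\lim_{r\downarrow0}\ \sup_{z,z'\in\overline{Q_1},\ 0<\rho\le r}\ \frac{|u(z)-u(z')|^2}{\rho\log(1/\rho)}\le C,$$
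*and $\mathbb P([u]_\alpha>y)\ge C^{-1}e^{-Cy^2}$ for all $y>0$ and $\alpha\in(0,\frac12)$.*

### Degenerate and singular equations

Now let $\pi$ be continuous and strictly increasing, with $\pi(0)=0$. Assume that it is *quasisymmetric*:
$$K^{-1}\le\frac{\pi(a+h)-\pi(a)}{\pi(a)-\pi(a-h)}\le K\qquad(a\in\mathbb R,\ h>0). \tag{Q}$$
We also make the qualitative assumption that, for some $m>0$,
$$0<\liminf_{|a|\to\infty}\frac{|\pi(a)|}{|a|^m}\le\limsup_{|a|\to\infty}\frac{|\pi(a)|}{|a|^m}<\infty. \tag{G}$$
The nonlinearity in (1) qualifies, with $K=1/\lambda$ and $m=1$, after subtracting $\pi(0)$. So does $|a|^{m-1}a$ for every $m>0$. Indeed, by homogeneity we may take $h=1$, and the ratio in (Q) is then positive, continuous, and tends to $1$ as $|a|\to\infty$.

On a bounded open rectangle $\mathcal O$ consider the Itô equation
$$\partial_tu=\partial_x^2\pi(u)+f+\sigma\xi. \tag{3}$$
A *solution* consists of progressively measurable fields $u,f,\sigma$ satisfying (3) in distributions, such that $u\in L^{m+1}(\Omega\times\mathcal O)$ and, for a constant $\Lambda>0$,
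$$|f|\le\Lambda(1+|u|)^{\min(m,1)},\qquad \sigma^2\le\Lambda(1+u\pi(u)).$$
No initial or boundary conditions are imposed. Put
$$D(a,b)=(a-b)(\pi(a)-\pi(b)),\qquad E=\iint_{\mathcal O}u\pi(u).$$
For $z\ne z'$, with $a=u(z)$ and $b=u(z')$, define
$$X(z,z')=\min\Big\{\frac{D(a,b)}{|x-x'|},\ \frac{|a-b|\,D(a,b)^{1/2}}{|t-t'|^{1/2}}\Big\},$$
where a quotient with zero denominator is $+\infty$. For the nonlinearity in (1),
$$\lambda|a-b|^2/\rho\le X\le2|a-b|^2/\rho. \tag{4}$$

**Theorem 2.** *Every solution of (3) is almost surely locally Hölder continuous in $\mathcal O$, after modification on a null set. There is $C=C(K)$ such that the following hold for every nondegenerate compact rectangle $\mathcal R\subset\mathcal O$.*

*(a) There is $r_0=r_0(\pi,\Lambda,\mathcal O,\mathcal R)>0$ such that, for $z,z'\in\mathcal R$ with $0<|z-z'|\le r_0$, all $M\ge1$ and all $\Sigma>0$,*
$$\mathbb P\Big(X(z,z')>CM,\ \ \|\sigma\|^2_{L^\infty(\mathcal O)}\le\Sigma,\ \ E\le\big(M/|z-z'|\big)^{1/C}\Big)\le Ce^{-M/(C\Sigma)}.$$

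*(b) Almost surely*
$$\mathcal L:=\lim_{r\downarrow0}\ \sup_{z,z'\in\mathcal R,\ 0<|z-z'|\le r}\ \frac{X(z,z')}{\log(1/|z-z'|)}\le C\|\sigma\|_{L^\infty(\mathcal O)}^2 .$$
*If $\sigma\equiv1$, then also $\mathcal L\ge1/C$ almost surely.*

Continuity of $u$ makes $\sigma$ locally bounded. Shrinking $\mathcal O$ therefore shows that $\mathcal L$ is always finite.

**Corollary 3.** *Let $\pi(u)=|u|^{m-1}u$ with $m>1$. Every solution of (3), including those constructed in [4], almost surely satisfies, locally uniformly as $r=|z-z'|\to0$,*
$$|u(z)-u(z')|=O\Big(\big(|x-x'|\log\tfrac1r\big)^{\frac1{m+1}}+\big(|t-t'|\log^2\tfrac1r\big)^{\frac1{m+3}}\Big).$$
*Suppose that $\sigma\equiv1$, that $s$ is a fixed time, and that $x_0$ is $\mathcal F_s$-measurable with $(s,x_0)\in\mathcal O$. Then, almost surely on $\{u(s,x_0)=0\}$, the bound without logarithms fails at $z'=(s,x_0)$.*

### Method and tools

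As in [1], we use an $H^{-1}$ martingale estimate and a Campanato iteration. The loss in (2) comes from freezing the coefficient $\pi'(u)$. We instead compare $u$ with solutions of the *nonlinear* equation
$$\partial_tv=\partial_x^2\pi(v), \tag{5}$$
as is customary in deterministic perturbation theory [7]. Degeneracy is handled by DiBenedetto's intrinsic scaling [8]. Intrinsic boxes depend on the solution, so we choose them to begin at stopping times. This keeps Itô calculus available at every step.

Besides elementary stochastic calculus and Sobolev embedding, we use three standard results.

* **Variational theory** [9, Theorems 4.2.4 and 4.2.5]. Let $V\subset H\subset V^*$ be a Gelfand triple and $p>1$. Let $A:V\to V^*$ be progressively measurable and hemicontinuous, with $-A$ monotone. Suppose that $(Aw,w)\le g-c\|w\|_V^p$ and $\|Aw\|_{V^*}^{p/(p-1)}\le g+C\|w\|_V^p$, with $c>0$ and $g\in L^1(dt\,d\mathbb P)$ adapted. Let $B$ be a progressive, square-integrable Hilbert–Schmidt process. Then the Cauchy problem for $dw=Aw\,dt+B\,dW$ has a unique solution in $L^p(dt\,d\mathbb P;V)$ that is continuous in $H$, and Itô's formula holds for $\|w\|_H^2$.
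* **Classical solvability** [10, Ch. V, §6]. If $\pi$ is smooth and $\pi'>0$, equation (5) on a rectangle with Lipschitz data on the parabolic boundary has a classical solution, continuous up to the boundary.
* **Strong differentiation** [11]. If $u\in L^p$ with $p>1$, then for a.e. $z$ the averages of $u$ over closed axis-parallel rectangles containing $z$ tend to $u(z)$ as their diameters tend to $0$.

## 2. Intrinsic boxes

Unless stated otherwise, $C$ depends only on $K$. We write $\langle g\rangle_Q$ for the average of $g$ over $Q$.

By (Q), each half of an interval $J$ carries a fraction of $|\pi(J)|$ between $1/(1+K)$ and $K/(1+K)$. Repeated bisection gives $\gamma=\gamma(K)\in(0,1)$ such that, for intervals $J'\subset J$,
$$C^{-1}\Big(\frac{|J'|}{|J|}\Big)^{1/\gamma}\le\frac{|\pi(J')|}{|\pi(J)|}\le C\Big(\frac{|J'|}{|J|}\Big)^{\gamma}. \tag{6}$$
If two adjacent intervals cover $J$, one of them contains a half of $J$. Hence
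$$D(a,c)\le C\big(D(a,b)+D(b,c)\big). \tag{7}$$
For $\omega>0$ and $q=|a-c|/\omega$, (Q) and (6) give
$$C^{-1}\min(q,q^{1+1/\gamma})\le\frac{D(a,c)}{D(c+\omega,c)}\le C\max(q,q^{1+1/\gamma}). \tag{8}$$

Let $\ell,M>0$ and $c\in\mathbb R$. The *intrinsic box* with top $(t,x)$ and parameters $(\ell,c,M)$ is
$$Q=(t-\tau,t)\times(x-\ell,x+\ell),$$
where the *height* $\omega>0$ and the *duration* $\tau$ are defined by
$$D(c+\omega,c)=M\ell,\qquad \tau=\ell\omega^2/M. \tag{9}$$
Both depend continuously on the parameters. We call $Q$ *good* if $\langle D(u,c)\rangle_Q\le M\ell$. By (8), a good box satisfies $\langle|u-c|\rangle_Q\le C\omega$.

To *normalize* $Q$, map it affinely onto $Q_1$, replace $u$ by $(u-c)/\omega$, and replace $\pi$ by
$$a\mapsto\frac{\pi(c+\omega a)-\pi(c)}{\pi(c+\omega)-\pi(c)}.$$
This preserves (Q), (G), equation (5) and the family of intrinsic boxes, and it divides $D$ by $M\ell$. Afterwards $c=0$ and $\pi(1)=\ell=\tau=\omega=M=1$. We write $rQ$ for the preimage of $Q_r$.

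The *standard box of height $\omega$* has
$$\ell=\omega^{-1/2},\qquad c=0,\qquad M=\omega^{3/2}\pi(\omega),\qquad \tau=1/\pi(\omega). \tag{10}$$

## 3. The equation without noise

Lipschitz bounds for $\pi(v)$ in one dimension are known in various settings [12, 13]. We need a local bound that is uniform over the class (Q). The proof uses Kruzhkov's doubling of variables; compare [14].

**Lemma 4.** *Suppose $\pi(1)=1$. Let $v\in L^{m+1}(Q_1)$ solve (5) in distributions, with $\iint_{Q_1}D(v,0)\le A$. Then*
$$|v|+|\partial_x\pi(v)|\le L(K,A)\quad\text{a.e. in }Q_{1/2}.$$

*Proof.* In Steps 1 and 2 we assume that $\pi$ is smooth with $\pi'>0$, and that $v$ is continuous on $\overline{Q_1}$ and classical in $(-1,0]\times(-1,1)$.

**Step 1: the gradient bound when $|v|\le B$.** In this step constants may depend on $B$. Put $p=\pi(v)$ and $\beta=\pi^{-1}$, so that $\beta'(p)p_t=p_{xx}$. For $a,b\in[\pi(-B),\pi(B)]$, (6) gives $|\beta(a)-\beta(b)|\le C|a-b|^\gamma$. With $F'=\beta$, define on this range
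$$\Phi(a,b)=\int_0^1\big[F(a)-F(sa+(1-s)b)\big]ds+(B+1)|a-b|+C_1|a-b|^{1+\gamma}.$$
Observe that
$$\int_0^1\beta'(sa+(1-s)b)\,ds=\frac{\beta(a)-\beta(b)}{a-b}\le C|a-b|^{\gamma-1}.$$
For $C_1$ large enough we therefore have, whenever $a\ne b$,
$$|a-b|\le\Phi\le C|a-b|,\qquad |\Phi_a|\le C,\qquad \Phi_{aa}\ge\beta'(a),\qquad \Phi_{bb}\ge0.$$

Fix $|x_0|\le\frac12$. Let $g(r)=r-r^2/8$, $C_2=4\max\Phi$ and $N\ge12C_2$. On $(-1,0]\times[-1,1]^2$ put
$$\Psi=\frac{N}{1+t}\,g(|x-y|)+C_2\big((x-x_0)^2+(y-x_0)^2\big),\qquad Z=\Phi(p(t,x),p(t,y))-\Psi .$$
We claim that $Z\le0$ if $N$ is large.

This holds when $|x|=1$, when $|y|=1$, and when $p(t,x)=p(t,y)$. Uniform continuity of $p$ gives $\limsup_{t\downarrow-1}\sup_{x,y}Z\le0$. A positive supremum would thus be attained at $t>-1$ and interior points $x\ne y$, with $a=p(t,x)\ne b=p(t,y)$.

Put $n=N/(1+t)$. At this maximum,
$$\Psi_{xx}=\Psi_{yy}=-n/4+2C_2\le0,\qquad |\Psi_x|\ge n/2-3C_2\ge n/4.$$
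From $Z_x=0$ we get $|p_x(t,x)|\ge n/C$. From $Z_{xx}\le0$ we get $\Phi_ap_{xx}\le-\Phi_{aa}p_x^2$ at $(t,x)$. Dividing by $\beta'(a)$ gives
$$\Phi_a\,p_t(t,x)\le-p_x(t,x)^2\le-n^2/C.$$
Likewise, $Z_{yy}\le0$ gives $\Phi_b\,p_t(t,y)\le0$. Hence
$$0\le Z_t\le-n^2/C+2n^2/N,$$
which is false for large $N$. This proves the claim.

Taking $x=x_0$ and $y\to x_0$ gives $|p_x|\le2N$ on $\overline{Q_{1/2}}$. Thus $v$ is $\gamma$-Hölder in $x$ there. By (5), the time derivative of its mean over $(-r,r)$ is at most $2N/r$ in absolute value. Consequently
$$|v(t,x)-v(0,0)|\le C(r^\gamma+|t|/r)\qquad(|x|\le r\le\tfrac12,\ -\tfrac12\le t\le0). \tag{11}$$

**Step 2: the supremum bound.** Suppose that $|v(z)|=\omega\ge1$, and that the standard box of height $\omega$ with top $z$ lies in $Q_{7/8}$. If $|v|\le2\omega$ on this box, normalize it and apply (11) with $B=2$. Then $|v|\ge\omega/2$ on a fixed fraction of the box, so
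$$A\ge C^{-1}\ell\tau\,\omega\pi(\omega)=C^{-1}\omega^{1/2}.$$
For $\omega\ge\omega_*(K,A)$ this is impossible. The closed box then contains a point where $|v|=2\omega$.

Since $\pi(\omega)\ge\omega^\gamma/C$, we may enlarge $\omega_*$ so that
$$\sum_{j\ge0}\big((2^j\omega_*)^{-1/2}+1/\pi(2^j\omega_*)\big)<\tfrac18 .$$
Starting from a point of $\overline{Q_{3/4}}$ where $|v|\ge\omega_*$, we could iterate indefinitely within $Q_{7/8}$. This contradicts the boundedness of $v$. Hence $|v|\le\omega_*$ on $\overline{Q_{3/4}}$. Step 1, applied on boxes of half-width $1/4$ and duration $1/16$, now bounds $p_x$ on $Q_{1/2}$.

**Step 3: approximation.** After an arbitrarily small parabolic dilation about the centre of $Q_1$, we may assume that $v$ solves (5) near $\overline{Q_1}$. Let $v_\varepsilon,p_\varepsilon$ be space-time mollifications of $v,\pi(v)$. Then $\partial_tv_\varepsilon=\partial_x^2p_\varepsilon$.

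Let $\tilde\pi$ be a mollification of $\pi$, affinely adjusted so that $\tilde\pi(0)=0$ and $\tilde\pi(1)=1$. It satisfies (Q) with the same $K$, and $\tilde\pi'>0$. Solve $\partial_tV=\partial_x^2\tilde\pi(V)$ classically in $Q_1$, with $\tilde\pi(V)=p_\varepsilon$ at $x=\pm1$. As initial datum take $v_\varepsilon(-1,\cdot)$, modified near $\pm1$ to match the lateral data. Choose the modification to have squared $H^{-1}$ norm at most $\varepsilon$.

The functions $h=V-v_\varepsilon$ and $q=\tilde\pi(V)-p_\varepsilon$ satisfy $h_t=q_{xx}$, with $q=0$ at $x=\pm1$. If $G$ is the inverse of the Dirichlet operator $-\partial_x^2$, then $\partial_tGh=-q$. Thus $\frac{d}{dt}\int hGh=-2\int hq$, and $\iint hq\le\varepsilon$.

For fixed $\varepsilon$, the maximum principle bounds $V$ uniformly as $\tilde\pi\to\pi$. We can therefore choose $\tilde\pi=\tilde\pi_\varepsilon$ so that $V=V_\varepsilon$ satisfies
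$$(1+|V_\varepsilon|+|v_\varepsilon|)\,|\tilde\pi_\varepsilon(V_\varepsilon)-\pi(V_\varepsilon)|\le\varepsilon .$$
It follows that
$$\iint(V_\varepsilon-v_\varepsilon)(\pi(V_\varepsilon)-p_\varepsilon)\le3\varepsilon .$$
Now $v_\varepsilon\to v$ in $L^{m+1}$ and $p_\varepsilon\to\pi(v)$ in $L^{(m+1)/m}$. By (G) and Young's inequality, $V_\varepsilon$ is bounded in $L^{m+1}$, and hence $\iint D(V_\varepsilon,v)\to0$. So $V_\varepsilon\to v$ a.e. along a subsequence, and (7) gives $\limsup\iint V_\varepsilon\tilde\pi_\varepsilon(V_\varepsilon)\le CA$. The bounds of Step 2 pass to the limit. ∎

## 4. Removing the noise in a box

Call an intrinsic box $Q=(s,t)\times I\subset\mathcal O$ *adapted* if $s$ is a stopping time, its top and parameters are $\mathcal F_s$-measurable, and $I$ takes finitely many values.

**Lemma 5.** *For an adapted box $Q$ there is a progressively measurable field $v$ that almost surely belongs to $L^{m+1}(Q)$ and solves (5) in $Q$. For all positive $\mathcal F_s$-measurable $\mu$ and $\Sigma$, it satisfies*
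$$\mathbb P\Big(\langle D(u,v)\rangle_Q>\mu,\ \ \langle\sigma^2\rangle_Q\le\Sigma,\ \ 32\ell^2\tau\langle|f|\rangle_Q^2\le\mu\ \Big|\ \mathcal F_s\Big)\le2\exp\Big(-\frac{\mu}{32\ell\Sigma}\Big).$$

*Proof.* We may treat each value of $I$ separately. Let $G$ be the inverse of the Dirichlet operator $-\partial_x^2$ on $I$. Let $V=L^{m+1}(I)$ and $H=H^{-1}(I)$, with $\|w\|_H^2=\int wGw$. The Green function satisfies $G(x,x)\le\ell/2$, so
$$\|Gw\|_\infty^2\le\tfrac\ell2\|w\|_H^2. \tag{12}$$
On the time interval of $\mathcal O$, solve
$$\partial_tw=\partial_x^2\big(\pi(u)-\pi(u-w)\big)+\mathbf 1_{(s,\infty)}(f+\sigma\xi)$$
with zero initial datum. The first term on the right is the functional $y\mapsto-\int_I(\pi(u)-\pi(u-w))y$ on $V$.

The variational theory applies with $p=m+1$. Monotonicity and hemicontinuity come from $\pi$. Coercivity and growth follow from (G), the bound on $f$, and $u\in L^{m+1}(\Omega\times\mathcal O)$. The squared Hilbert–Schmidt norm of the noise coefficient is at most $\int_IG(x,x)\sigma^2$.

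Testing in $H$ with $-\phi''$, for $\phi\in C_c^\infty(I)$, shows that the equation for $w$ holds in distributions. Subtracting it from (3) shows that $v=u-w$ solves (5) in $Q$. By Itô's formula, $w=0$ up to time $s$, and for $r\ge s$,
$$\|w(r)\|_H^2+2\int_s^r\!\!\int_ID(u,v)=\int_s^r\!\!\int_I\big(2fGw+G(x,x)\sigma^2\big)+2N_r, \tag{13}$$
where $N_r=\int_s^r\int_I\sigma\,(Gw)\,\xi$.

Put $R=2|Q|\mu$ and $S=\ell|Q|\Sigma$. The asserted bound is $2e^{-R/(64S)}$, so we may assume $S\le R/2$. Let $T$ be the minimum of $t$ and the first time at which $\|w\|_H^2=R$.

On the event in the statement we have $\ell(\iint_Q|f|)^2\le R/32$ and $\ell\iint_Q\sigma^2\le S$. By (12), the integral on the right of (13) at $r=T$ is at most $R/4+R/4$. Also, the quadratic variation satisfies $[N]_T\le RS/2$.

If $N_T<R/8$, then (13) forces $T=t$ and $\iint_QD(u,v)\le3R/8<|Q|\mu$. The event is therefore contained in $\{N_T\ge R/8,\ [N]_T\le RS/2\}$. The exponential martingale inequality bounds its conditional probability by $e^{-R/(64S)}$. ∎

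## 5. An adapted Campanato iteration

**Lemma 6.** *There are constants $\theta\in(0,\frac14]$, $\delta\in(0,1]$, $L\ge1$ and $C_*\ge\max(16,1/\theta)$, depending only on $K$, with the following property.*

*Let $Q$ be adapted, with initial time $s$, and let $v$ be given by Lemma 5. Let $M^+\in[M/2,2M]$ and $z^+\in\overline{\frac14Q}$ be $\mathcal F_s$-measurable, with $z^+$ taking finitely many values. Then there is an adapted box $Q^+\subset Q$, with top $z^+$ and parameters $(\theta\ell,c^+,M^+)$, such that*
$$|c^+-c|\le L\omega,\qquad \omega^+\le\omega/2,\qquad \tau/C_*\le\tau^+\le\tau/4. \tag{14}$$
*Moreover, $Q^+$ is good whenever $Q$ is good and $\langle D(u,v)\rangle_Q\le\delta M\ell$.*

*Proof.* Normalize $Q$. This change of variables is $\mathcal F_s$-measurable, and afterwards $M^+\in[\frac12,2]$. If $Q$ is good and $\langle D(u,v)\rangle_Q\le1$, then (7) and Lemma 4 give
$$|v|+|\partial_x\pi(v)|\le L\quad\text{in }Q_{1/2}. \tag{15}$$
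This fixes $L$.

For $|b|\le L$, let $\omega(b)$ and $\tau(b)$ be the height and duration for the parameters $(\theta,b,M^+)$. By (6),
$$C^{-1}h^{1+1/\gamma}\le D(b+h,b)\le Ch\qquad(0<h\le1).$$
For small $\theta$ it follows that
$$\theta/C\le\omega(b)\le C\theta^{\gamma/2}\le\tfrac12,\qquad \theta^3/C\le\tau(b)\le2\theta\,\omega(b)^2\le\tfrac14. \tag{16}$$

**Choice of the box.** Fix $0\le\phi\in C_c^\infty(-1,1)$ with integral $1$. Write $z^+=(t^+,x^+)$ and
$$\bar v(t)=\int v(t,x^++\theta y)\phi(y)\,dy.$$
By (5), $\bar v$ has a continuous version. This version is adapted, since it is the limit of its backward time averages. Let $b(t)$ be the point of $[-L,L]$ nearest to $\bar v(t)$, and define
$$s^+=\inf\{t\ge-\tfrac12:\ t+\tau(b(t))\ge t^+\},\qquad c^+=b(s^+).$$
In the original variables, $s^+$ is a stopping time. The continuous function $t+\tau(b(t))$ is at most $-\frac14\le t^+$ at $t=-\frac12$, and it exceeds $t^+$ at $t=t^+$. Hence $s^++\tau(c^+)=t^+$.

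The box with top $z^+$ and parameters $(\theta,c^+,M^+)$ thus begins at $s^+$. It is adapted and lies in $Q_{1/2}$. Once $\theta$ is fixed, (16) gives (14).

**Goodness.** Suppose that $Q$ is good and $\langle D(u,v)\rangle_Q\le\delta$, so that (15) holds. For a.e. $t$, the number $\bar v(t)$ is a value of $v(t,\cdot)$ in $[x^+-\theta,x^++\theta]$. Therefore $|\pi(v)-\pi(\bar v)|\le2L\theta$ on $Q^+$. By (6),
$$D(v,\bar v)\le C\theta^{1+\gamma}\quad\text{on }Q^+.$$
Equations (5) and (15) give $|\bar v'|\le C/\theta$. Thus $|\bar v-c^+|\le C\tau^+/\theta\le C(\omega^+)^2$ on $Q^+$. By (8) and (16),
$$D(\bar v,c^+)\le C\omega^+\theta\le C\theta^{1+\gamma/2}.$$
Since $|Q^+|\ge\theta^4/C$, (7) yields
$$\langle D(u,c^+)\rangle_{Q^+}\le C\theta^{1+\gamma/2}+C\delta\theta^{-4},$$
with $C$ independent of $\theta$ and $\delta$. Choose first $\theta$ and then $\delta$ so that this is at most $\theta/2\le M^+\theta$. ∎

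Define $\epsilon\in(0,\frac14]$ by $C_*^\epsilon=2$. Call a deterministic point *regular* if strong differentiation holds there for $u$ almost surely. By Fubini's theorem, almost every point is regular.

**Proposition 7.** *Let $z\ne z'$ be regular. Suppose that the two boxes with tops $z,z'$ and deterministic parameters $(\ell_0,0,M_0)$ lie in $\mathcal O$. Suppose also that their height and duration satisfy $\omega_0\ge1$ and $\Lambda\tau_0\le c_*$, where $c_*=c_*(K)>0$ is small. Put*
$$d=\frac{|x-x'|}{\ell_0}+\frac{|t-t'|}{\tau_0},$$
*and for $\Sigma>0$ let*
$$\mathcal A=\Big\{E\le\ell_0^3\omega_0^2,\ \ \sigma^2\le\Sigma\Big(1+\frac{u\pi(u)}{M_0\ell_0}\Big)\text{ a.e. in }\mathcal O\Big\}.$$
*Then, whenever $M_0\min(d,1)^\epsilon\le M\le M_0$,*
$$\mathbb P\Big(\mathcal A\cap\big\{X(z,z')>CM\ \text{ or }\ |u(z)|+|u(z')|>C\omega_0\big\}\Big)\le Ce^{-M/(C\Sigma)}.$$

*Proof.* We may assume $t'\le t$ and $M\ge\Sigma$.

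**Two chains of boxes.** Starting from the given box $P_0$ with top $z$, use Lemma 6 to construct adapted boxes $P_k$ with top $z$ and parameters $(\ell_k,c_k,M_k)$. The $M_k$ are chosen as follows. Put
$$d_k=\frac{|x-x'|}{\ell_k}+\frac{|t-t'|}{\tau_k}.$$
By (14), $4d_k\le d_{k+1}\le C_*d_k$. Let $n$ be the first index with $d_n\ge1/(4C_*)$, and set
$$M_{k+1}=\min(2M_k,\,Md_k^{-\epsilon})\quad(k<n),\qquad M_{k+1}=2M_k\quad(k\ge n).$$
This choice is determined by $P_0,\dots,P_k$, so it has the measurability that Lemma 6 requires.

It also satisfies $M_{k+1}\ge M_k/2$. For $k=0<n$ this follows from $Md^{-\epsilon}\ge M_0$. For $1\le k<n$ it follows from
$$M_k\le Md_{k-1}^{-\epsilon}\le2Md_k^{-\epsilon}\qquad(1\le k\le n).$$
The same inequality gives $M_n\le CM$ if $n\ge1$. If $n=0$, the hypothesis on $M$ gives this bound.

By induction, $M_k\ge\min(2^kM_0,Md_{k-1}^{-\epsilon})$ for $1\le k\le n$. Therefore
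$$M_k\ge M\min(2^k,4^{\epsilon(n-k)})\quad(k\le n),\qquad M_k\ge2^{k-n}M\quad(k\ge n). \tag{17}$$

If $n\ge1$, then $d_n<\frac14$, so $z'\in\overline{\frac14P_n}$. The second chain agrees with the first up to $P_n$. After that it uses the top $z'$ and the same numbers $M_k$. It is adapted because $\{n\le k\}$ is determined by its boxes of index at most $k$. If $n=0$, which is a deterministic condition, start the second chain from the given box with top $z'$.

**All boxes are good with high probability.** The argument is the same for both chains. On $\mathcal A$ the initial box is good, since $\ell_0\tau_0\cdot M_0\ell_0=\ell_0^3\omega_0^2$.

Suppose that $\mathcal A$ holds and $P_k$ is good. We have $|c_k|\le2L\omega_0$, $\omega_k\le\omega_0$ and $M_k\ell_k\le M_0\ell_0$. By (7) and (8), $\langle u\pi(u)\rangle_{P_k}\le CM_0\ell_0$ and $\langle|u|\rangle_{P_k}\le C\omega_0$. Hence
$$\langle\sigma^2\rangle_{P_k}\le C\Sigma,\qquad \langle|f|\rangle_{P_k}\le C\Lambda\omega_0 .$$
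The sequence $\ell_k\tau_k/M_k$ decreases from $\tau_0^2/\omega_0^2$. For small $c_*$ we thus have
$$32\ell_k^2\tau_k\langle|f|\rangle_{P_k}^2\le C\Lambda^2\tau_0^2\,M_k\ell_k\le\delta M_k\ell_k.$$
By Lemma 6, $P_{k+1}$ is good unless the event of Lemma 5 occurs in $P_k$, with $\mu=\delta M_k\ell_k$ and with $C\Sigma$ in place of $\Sigma$. By (17), the union of these events has probability at most
$$2\,\mathbb E\sum_{k\ge0}e^{-M_k/(C\Sigma)}\le Ce^{-M/(C\Sigma)}.$$

**Conclusion.** Suppose that all boxes are good. Then $|\langle u\rangle_{P_k}-c_k|\le C\omega_k\to0$, so $c_k\to u(z)$. The levels of the second chain tend to $u(z')$. By (14), both limits lie within $2L\omega_0$ of $0$ and within $2L\omega_n$ of $c_n$. With $a=u(z)$ and $b=u(z')$, (7)–(9) give
$$D(a,b)\le CM_n\ell_n,\qquad |a-b|^2D(a,b)\le C\omega_n^2M_n\ell_n=CM_n^2\tau_n .$$
Since $d_n\ge1/(4C_*)$, either $\ell_n\le C|x-x'|$ or $\tau_n\le C|t-t'|$. In both cases $X(z,z')\le CM_n\le CM$. ∎

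## 6. Proofs of Theorem 2 and Corollary 3

We apply Proposition 7 with the standard boxes (10) of height $\omega$. They are admissible at all points of $\mathcal R$ once $\omega\ge\omega_1(\pi,\Lambda,\mathcal O,\mathcal R)$, and we may assume $\pi(\omega_1)\ge1$. For these boxes $\ell_0^3\omega_0^2=\omega^{1/2}$.

### Continuity

Let $z,z'\in\mathcal R$ be regular, and put $B=1+|u(z)|+|u(z')|$. Take $M=M_0$ and $\Sigma=\Lambda M_0\ell_0$. The condition on $\sigma$ in $\mathcal A$ then holds automatically, and
$$\mathbb P\Big(\{E\le\omega^{1/2}\}\cap\{X>C\omega^{3/2}\pi(\omega)\text{ or }B>C\omega\}\Big)\le Ce^{-\omega^{1/2}/(C\Lambda)}.$$
For each $N$, all moments of $\mathbf 1_{\{E\le N\}}(X+B)$ are therefore bounded uniformly in $z,z'$. The definition of $X$ and (6) give
$$\pi(1)\,|u(z)-u(z')|^{3+1/\gamma}\le CB^{1/\gamma}(B^2X+X^2)\,|z-z'|.$$
With $2\nu=(3+1/\gamma)^{-1}$, it follows for every $q<\infty$ that
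$$\mathbb E\big[\mathbf 1_{\{E\le N\}}|u(z)-u(z')|^q\big]=O(|z-z'|^{2\nu q}),$$
uniformly over regular pairs. Integrating in $z,z'$ shows that $u\in W^{3\nu/2,q}(\mathcal R)$ almost surely. For large $q$ this space embeds in $C^\nu(\mathcal R)$.

From now on $u$ denotes the continuous version. It is adapted, and every point is regular for it.

### Part (a)

Put $r=|z-z'|$. Choose $\omega$ so that
$$M_0=Mr^{-\epsilon/2}\quad\text{if }M\le r^{-1/4},\qquad M_0=M\quad\text{otherwise}.$$
In the first case, $d\le2rM_0\le2r^{5/8}\le r^{1/2}$ for small $r$, so $M_0d^\epsilon\le M$. Thus $M$ is admissible in both cases.

In both cases we also have $M_0\ge(M/r)^{\epsilon/2}$. By (6), $\pi(\omega)\le C\pi(1)\omega^{1/\gamma}$. For small $r$ it follows that $\omega\ge\omega_1$ and $\omega^{1/2}\ge(M/r)^{1/C}$. Proposition 7 now gives (a).

### The upper bound in (b)

Fix an integer $N=N(K)\ge2/\nu$. Let $\Gamma_j$ be a product grid in $\mathcal R$ with mesh at most $2^{-Nj}$ and $O(2^{2Nj})$ points. Fix a rational $\Sigma>0$. By (a) and Borel–Cantelli, almost surely on $\{\|\sigma\|_\infty^2\le\Sigma\}$ and for all large $j$,
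$$X(\tilde z,\tilde z')\le C\Sigma j\qquad(\tilde z,\tilde z'\in\Gamma_j,\ 0<|\tilde z-\tilde z'|\le2^{-j}).$$

Let $2^{-j-1}<|z-z'|\le2^{-j}$, and suppose that $X(z,z')\ge1$. Since $u$ is bounded on $\mathcal R$, the increment $|u(z)-u(z')|$ is at least a positive random constant times $2^{-j}$.

Choose $\tilde z,\tilde z'\in\Gamma_j$ within $2\cdot2^{-Nj}$ of $z,z'$ without increasing the difference in either coordinate. To do so, round each coordinate inwards, or to a common value if no grid value lies between the two.

By $\nu$-Hölder continuity, this changes the values of $u$ by $O(2^{-2j})$. For large $j$, the interval between the new values therefore contains the middle half of the interval between the old ones. By (6),
$$X(z,z')\le CX(\tilde z,\tilde z')\le C\Sigma j.$$
Since $\Sigma$ was an arbitrary positive rational, the upper bound follows.

### The lower bound in (b)

Let $\sigma\equiv1$. Then (3) holds almost surely for all test functions simultaneously. Fix $\varphi\in C_c^\infty(Q_{1/2})$ with $\|\varphi\|_2=1$. For an intrinsic box $Q$, let $\varphi_Q$ be $\varphi$ composed with the affine map $Q\to Q_1$, and put
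$$g_Q=(\ell\tau)^{-1/2}\xi(\varphi_Q).$$
Suppose that $Q\subset\mathcal O$ and $|u-c|\le B\omega$ on $Q$. Then $|\pi(u)-\pi(c)|\le C_BM\ell/\omega$ there. Testing (3) with $\varphi_Q$ and using (9) gives
$$|g_Q|\le C_B\sqrt M+C\sqrt{\ell\tau}\,\|f\|_{L^\infty(Q)}. \tag{18}$$

Fix a segment $\{s\}\times J$ in the interior of $\mathcal R$. Put $\ell=2^{-j}$ and $M=\kappa j$, with $\kappa>0$ to be chosen. Take $\lfloor|J|/(2\ell)\rfloor$ disjoint intervals $(x_i-\ell,x_i+\ell)\subset J$. Over each, take the intrinsic box $Q^i$ with *initial* time $s$ and parameters $(\ell,c_i,M)$, where $c_i=u(s,x_i)$.

These boxes are disjoint and $\mathcal F_s$-measurable, so the $g_{Q^i}$ are independent standard Gaussians. By Borel–Cantelli, almost surely
$$\max_i g_{Q^i}^2\ge j/2\quad\text{for all large }j. \tag{19}$$

The $c_i$ are bounded. By (9), $\ell^4\le\tau_i\le\ell$ for all $i$ when $j$ is large. On $\{\mathcal L<\kappa\}$, for large $j$ and $(t,x)\in Q^i$, we therefore have
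$$|u(t,x_i)-c_i|^2D(u(t,x_i),c_i)\le\kappa^2\tau_i\log^2(1/\tau_i)\le16M^2\tau_i=16\,\omega_i^2M\ell$$
and
$$D(u(t,x),u(t,x_i))\le\kappa\ell\log(1/\ell)\le M\ell .$$
By (7) and (8), $|u-c_i|\le C\omega_i$ on $Q^i$. Then (18) gives $\max_i|g_{Q^i}|\le C\sqrt{\kappa j}+o(1)$. For small $\kappa=\kappa(K)$ this contradicts (19). Hence $\mathcal L\ge\kappa$ almost surely, and Theorem 2 is proved. ∎

### Proof of Corollary 3

The upper bound follows from $\mathcal L<\infty$ and $D(a,b)\ge2^{1-m}|a-b|^{m+1}$. The solutions constructed in [4] are distributional, belong to $L^{m+1}(\Omega\times\mathcal O)$, and have $f=0$ and $\sigma^2\le\Lambda(1+|u|^{m+1})$. They are therefore solutions in our sense.

For the last assertion, take boxes with initial time $s$, centre $x_0$, $c=0$, $M=1$ and height $\omega=2^{-j}$. They have $\ell=\omega^{m+1}$ and $\tau=\omega^{m+3}$. The supports of the corresponding $\varphi_Q$ are disjoint. The $g_Q$ are thus independent standard Gaussians, and they are almost surely unbounded. On $\{u(s,x_0)=0\}$, a bound without logarithms would make them bounded, by (18). ∎

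## 7. Proof of Theorem 1

Assume $\pi(0)=0$. Constants now depend only on $\lambda$. The estimate in the next lemma is essentially [1, Lemma 1]. We include a construction because [1] treats well-posedness informally.

**Lemma 8.** *Equation (1) has a unique progressively measurable distributional solution on $\mathbb R^2$ with $\sup_z\mathbb E\iint_{z+Q_1}u^2<\infty$. It is stationary in space and time, and*
$$\mathbb E\exp\Big(\frac1C\iint_{(-3,3)^2}u^2\Big)\le C.$$

*Proof.* Let $\kappa=\sqrt\lambda/3$, $\eta(x)=1/\cosh(\kappa x)$ and $G=(\kappa^2-\partial_x^2)^{-1}$. Then $|\eta'|\le\kappa\eta$ and $|\eta''|\le\kappa^2\eta$. Use the Gelfand triple with
$$\|u\|_V=\|\eta u\|_2,\qquad \|u\|_H^2=\int\eta u\,G(\eta u).$$
The operator $Au=\partial_x^2\pi(u)-u$ is Lipschitz from $V$ to $V^*$.

Let $y=\eta(u-v)$ and $p=\pi(u)-\pi(v)$. Since $\|u-v\|_H^2=\kappa^2\|Gy\|_2^2+\|\partial_xGy\|_2^2$, integration by parts gives
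$$\begin{aligned}\int (Gy)\,\eta\,\partial_x^2p&=-\int y\eta p+\int (Gy)(\kappa^2\eta+\eta'')p+2\int(\partial_xGy)\eta'p\\&\le-\lambda\|u-v\|_V^2+3\kappa\|u-v\|_H\|u-v\|_V .\end{aligned}$$
Hence
$$2(Au-Av,u-v)\le-\lambda\|u-v\|_V^2-\|u-v\|_H^2. \tag{20}$$
The embedding $L^2\to H$ has squared Hilbert–Schmidt norm $\kappa^{-2}$. So the Cauchy problem is well posed, and
$$d\|u\|_H^2\le\big(\kappa^{-2}-\lambda\|u\|_V^2-\|u\|_H^2\big)dt+dN,\qquad d[N]\le4\kappa^{-2}\|u\|_H^2\,dt,$$
for a local martingale $N$.

Put $b=\kappa^2/4$ and $Y=e^{b\|u\|_H^2}$. By Itô's formula, the drift of $Y$ is at most
$$bY\big(\kappa^{-2}-\lambda\|u\|_V^2-\tfrac12\|u\|_H^2\big)\le C-Y.$$
Thus $\mathbb EY\le C$ at all times for a solution started from $0$. Moreover, $Y_t\exp\big(b\int_{-3}^t(\lambda\|u\|_V^2-\kappa^{-2})\big)$ is a supermartingale. This proves the exponential bound, uniformly for solutions started from $0$ at a time $s\le-3$.

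By (20), these solutions converge in $L^2(\Omega\times(-T,T);V)$ for every $T$ as $s\to-\infty$. The limit solves (1), and Fatou's lemma gives the exponential bound for it. Translating $\eta$ gives equivalent norms, so the construction commutes with translations of the noise. The limit is therefore stationary.

Finally, any solution in the stated class belongs to $L^2(\Omega\times(s,s+1);V)$, uniformly in $s$. It is thus a variational solution, and (20) gives uniqueness on letting $s\to-\infty$. ∎

**Proof of Theorem 1(a).** The solution satisfies (3) with $K=1/\lambda$, $m=\Lambda=1$, $f=-u$ and $\sigma=1$. It is continuous by Theorem 2.

Take $\mathcal O=(-3,3)^2$ and $z,z'\in\overline{Q_1}$. For parameters $(\ell_0,0,M)$, (9) gives
$$M\ell_0\le\omega_0^2\le M\ell_0/\lambda,\qquad \tau_0\le\ell_0^2/\lambda .$$
Fix $\ell_0=\ell_0(\lambda)\le1$ so that $\tau_0\le\min(c_*,1)$. For $M\ge1/\ell_0$, apply Proposition 7 with $M_0=M$ and $\Sigma=1$. Together with Lemma 8, it gives
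$$\mathbb P\big(X(z,z')>CM\text{ or }|u(z)|^2>CM\big)\le Ce^{-M/C}+\mathbb P(E>\ell_0^4M)\le Ce^{-M/C}.$$
By (4) and stationarity, the first inequality of (a) follows when $\rho\le1$. For $\rho>1$ it follows from the bound on $u(z)$.

For the second inequality, let $\Gamma_j=\overline{Q_1}\cap(4^{-j}\mathbb Z\times2^{-j}\mathbb Z)$ and
$$U=\sup_{j\ge0}\ \max\Big\{\frac{|u(z)-u(z')|}{\sqrt{(j+1)2^{-j}}}:\ z,z'\in\Gamma_j,\ \rho(z,z')\le8\cdot2^{-j}\Big\}.$$
There are at most $C8^j$ pairs at level $j$. For large $y$,
$$\mathbb P(U>y)\le\sum_{j\ge0}C8^je^{-(j+1)y^2/C}\le Ce^{-y^2/C}.$$
Suppose $2\cdot2^{-j}<\rho(z,z')\le4\cdot2^{-j}$. Telescoping along nearest points in $\Gamma_j,\Gamma_{j+1},\dots$ gives
$$|u(z)-u(z')|\le CU\sum_{i\ge j}\sqrt{(i+1)2^{-i}}\le CU\sqrt{\rho\log(e+1/\rho)}.$$
This proves the second inequality. The bound on $[u]_\alpha$ follows because $\rho^{1-2\alpha}\log(e+1/\rho)\le C/(1-2\alpha)$ for $\rho\le3$.

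**Proof of Theorem 1(b).** The two-sided bound follows from Theorem 2(b) and (4), since $\log(1/\rho)$ and $\log(1/|z-z'|)$ are comparable for nearby points.

For the tail bound, fix $\varphi\in C_c^\infty(Q_1)$ with $\iint\varphi=0$ and $\|\varphi\|_2=1$. With $c=u(0,0)$, equation (1) gives
$$\xi(\varphi)=\iint\Big((u-c)(\varphi-\partial_t\varphi)-(\pi(u)-\pi(c))\,\partial_x^2\varphi\Big).$$
Hence $|\xi(\varphi)|\le C[u]_\alpha$. Since $\xi(\varphi)$ is a standard Gaussian, the lower tail bound follows. ∎
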